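\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title{Ergodicity of hard balls in a box\\ or in a Sinai billiard table}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any number $N\ge2$ of hard balls in a rectangular box, or in a Sinai billiard table with analytic scatterers, form an ergodic system on each energy surface. The dimension $d\ge 2$ and the masses are arbitrary. The radius is fixed: it only has to leave the configuration space connected and to avoid a countable set that contains no small radii. The result follows from an ergodicity criterion for cylindric billiards, conjectured by Sim\'anyi and Sz\'asz, which we prove for nondegenerate families of cylinders.
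\end{abstract}

\section{Result}

Statistical mechanics presupposes that the long time behavior of an isolated gas in a container depends only on its energy. Noninteracting particles in a dispersing table do not have this property, since each of them keeps its own energy. Dolgopyat and N\'andori \cite{DN} began the study of the collisions that should remove this obstruction, by finding the law of the first encounter of two particles as their radius tends to zero. Here we keep the radius fixed and show that collisions do remove it, for any number of particles. The proof also applies to a container with flat walls, the classical setting of Sinai's ergodic hypothesis \cite{Si63}.

Fix $d\ge2$, $N\ge2$ and positive masses $m_1,\dots,m_N$. By a \emph{container} we mean either a rectangular box in $\R^d$ or a Sinai table. A Sinai table is a flat $d$-torus minus a finite nonempty set of disjoint convex scatterers with real analytic boundaries of positive curvature. The horizon need not be finite. In the container, $N$ balls of radius $r$ move freely and collide elastically with each other and with the boundary.

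\begin{theorem}\label{thm1}
For every container and every $N$ there is a countable set $\mathcal R\subset(0,\infty)$, bounded away from zero, with the following property. If $r\notin\mathcal R$ and the space of configurations without contacts is nonempty and connected, then the flow is ergodic for the Liouville measure on each surface of positive energy. It is moreover a Bernoulli flow.
\end{theorem}

The hypotheses hold for all sufficiently small $r$. For two discs in a planar table, for instance, the fraction of the energy carried by the first disc equidistributes in $[0,1]$ along almost every trajectory.

Theorem \ref{thm1} is a special case of a result on cylindric billiards. Let $\T^D=\R^D/\Gamma$ be a flat torus. Let $A_i$, for $i$ in a finite set, be subspaces spanned by vectors of $\Gamma$, such that $L_i=A_i^\perp$ has dimension at least two. Let $K_i\subset L_i$ be a bounded open convex set with analytic boundary of positive curvature. The distinct $\Gamma$-translates of $K_i+A_i$ are the \emph{cylinders of type $i$}. Different types are assumed to give different cylinders. We make the nondegeneracy assumption
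\begin{itemize}
\item[(ND)] for every $q\in\R^D$, the outer normals at $q$ of the cylinders whose boundaries contain $q$ lie in an open half space.
\end{itemize}
Let $\cD\subset\T^D$ be a connected component of the complement of the closed cylinders. We call $i$ a \emph{wall} if some point of $\partial\cD$ lies on the boundary of a cylinder of type $i$ and of no other cylinder.

Given a set $I$ of walls, join $i,j\in I$ when $L_i$ and $L_j$ are not orthogonal. For each connected component of this graph take the span of its spaces $L_i$. These spans $E_1,\dots,E_k$ are the \emph{blocks} of $I$. They give an orthogonal decomposition
\begin{equation}\label{eq:blocks}
\R^D=E_0\oplus E_1\oplus\dots\oplus E_k,\qquad v=v_0+v_1+\dots+v_k .
\end{equation}
We say that $I$ is \emph{irreducible} if $\R^D$ is a block, and \emph{reducible} otherwise. Collisions with the walls in $I$ preserve
\[
h_I(v)=(v_0,|v_1|^2,\dots,|v_k|^2).
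\]
So the billiard cannot be ergodic if the set of all walls is reducible. There is no other obstruction.

\begin{theorem}\label{thm2}
Assume (ND). If the set of all walls of $\cD$ is irreducible, then the billiard flow on $\cD\times S^{D-1}$ is ergodic and Bernoulli.
\end{theorem}

\begin{remark}
For hard balls on a torus without scatterers, the work of Sinai \cite{Si70}, Sinai and Chernov \cite{SC87}, and Kr\'amli, Sim\'anyi and Sz\'asz \cite{KSS90} led to the proof of ergodicity for all $N$ by Sim\'anyi \cite{S09,S13}. In a box, ergodicity was to our knowledge known only for $N=2$ \cite{S99}. Any number of balls confined to separate cells were treated in \cite{BLPS92}. The criterion of Theorem \ref{thm2} was conjectured, for spherical cylinders, in \cite{SS00}. It was proved for orthogonal cylinders in \cite{Sz94} and for a class of disjoint cylinders in \cite{S04}. Hyperbolicity was obtained under a stronger condition in \cite{S02}. We use both (ND) and analyticity, and we obtain no rate of mixing.
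\end{remark}

\section{Preliminaries}\label{sec:pre}

It is convenient to allow all speeds. Let $\Omega=\cD\times(\R^D\setminus\{0\})$, let $\mu$ be Lebesgue measure on $\Omega$ and let $\Phi^t$ be the flow. In all estimates the speed is restricted to a fixed compact subinterval of $(0,\infty)$. We write $N_\delta(X)$ for the $\delta$-neighborhood of $X$, $\area$ for the Hausdorff measure of dimension $2D-1$, and $P_i$ for the orthogonal projection to $L_i$.

A collision is \emph{regular} if it is transversal and takes place on just one cylinder. Otherwise it is \emph{singular}. A piece of trajectory is regular if all its collisions are. The endpoints of a segment are always taken in $\Omega$. By the theorem of Burago, Ferleger and Kononenko \cite{BFK98}, (ND) implies that the number of collisions in a regular segment of unit duration is uniformly bounded.

Near the initial point of a regular segment, $\Phi^t$ is analytic. A tangent vector evolves as a \emph{Jacobi field} $\xi(t)=(J(t),\dot J(t))$, where $J$ and $\dot J$ are the variations of position and velocity. The form
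\[
\omega\big((J,\dot J),(K,\dot K)\big)=\langle\dot J,K\rangle-\langle J,\dot K\rangle
\]
is preserved. Put $Q=\langle J,\dot J\rangle$. In free flight $\ddot J=0$ and $\dot Q=|\dot J|^2$. At a collision with unit normal $n$, reflection $R_n$ and second fundamental form $\mathrm{II}$, differentiating the collision law gives
\[
J^+=R_nJ,\qquad Q^+=Q+2|\langle v,n\rangle|\,\mathrm{II}(u,u),\qquad
u=J-\frac{\langle J,n\rangle}{\langle v,n\rangle}v .
\]
Thus $Q=\frac12\frac{d}{dt}|J|^2$ is nondecreasing. Consequently, if $Q(s)\le0$, then $|J|$ is nonincreasing on $[0,s]$ and
\begin{equation}\label{eq:energy}
Q(s)-Q(s')\le -Q(s')\le\frac{|J(0)|^2}{2s'},\qquad 0<s'\le s .
\end{equation}
If in addition there is no collision in $[0,s']$, then $|\dot J(0)|\le|J(0)|/s'$.

The function $Q$ is constant on a segment if and only if $\dot J\equiv0$ and
\begin{equation}\label{eq:neutral}
P_iJ\ \text{ is parallel to }\ P_iv\quad\text{at each collision, $i$ being its type.}
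\end{equation}
Such a field, and its value $J$ at any time, are called \emph{neutral}. Translating the initial position by a small neutral vector changes none of the velocities and normals of the segment, hence it does not change the neutral space. A segment is \emph{sufficient} if its neutral space is $\R v$. If only walls in $I$ are met, the neutral space contains
\[
\cN_I(v)=E_0\oplus\R v_1\oplus\dots\oplus\R v_k .
\]
The vectors $(J,0)$ with $J\in\cN_I(v)$ are spanned by the Hamiltonian vector fields of the components of $h_I$.

The fields with $\dot J(0)=0$ have nondecreasing $|J|$ for $t\ge 0$. So they satisfy $\dot J(t)=B_tJ(t)$ with a symmetric matrix $B_t\ge0$, whose kernel is the neutral space of $[0,t]$ at time $t$. In particular, this neutral space is the orthogonal complement of the range of $\partial v(t)/\partial q(0)$.

The \emph{conormal} of a hypersurface $H=\{g=0\}\subset\Omega$ is the vector $\xi$ with $dg=\omega(\xi,\cdot)$. The conormal of $\Phi^tH$ is $\xi(t)$, and the sign of $Q(\xi)$ does not depend on the choice of $g$.

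Let $\cS_n$ be the closure of the set of points whose forward trajectory has a singular collision by time $n$.

\begin{lemma}\label{lem:sing}
The set $\cS_n$ is subanalytic of dimension at most $2D-1$, and
\begin{equation}\label{eq:mink}
\limsup_{\delta\to0}\delta^{-1}\mu(N_\delta(X))\le2\area(X)<\infty
\quad\text{for every compact }X\subset\cS_n .
\end{equation}
Near area-almost every one of its points, $\cS_n$ is an analytic hypersurface tangent to the flow, whose conormal satisfies $J\perp v$ and $Q<0$ up to the first singular time.
\end{lemma}

\begin{proof}
The number of collisions before the singular one is bounded. So the set is defined by finitely many analytic conditions with quantifiers over bounded sets, and is subanalytic \cite{BM88}. Up to sets of smaller dimension it consists of two kinds of trajectories.

Those of the first kind arrive at time $t$ at a codimension two stratum $Y$ of an intersection of two boundaries, with $v\notin TY$. They form a hypersurface whose tangent space is given by $K(t)\in TY\oplus\R v$. Those of the second kind are tangent at time $t$ to a cylinder of type $i$, with $P_iv\ne0$. They form a hypersurface whose tangent space is given by the condition that $K(t)$ be tangent to the cylinder.

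In both cases the conormal has $J(t)=0$ and $0\ne\dot J(t^-)\perp v$. Therefore $Q<0$ at all earlier times, and the conserved quantity $\langle J,v\rangle$ vanishes. Finally, a compact subanalytic set is the analytic image of a compact manifold of the same dimension \cite{BM88}. So its closed subsets are rectifiable, and their Minkowski content equals their area \cite[3.2.39]{F69}.
\end{proof}

By time reversal, past singularities have conormals with $Q>0$. Hence almost every point of $\cS_n$ has a regular backward trajectory.

Next we state the facts we need from Pesin theory. Suppose that almost every trajectory has a sufficient segment. Then the flow is hyperbolic on each energy surface, and the following holds.
\begin{itemize}
\item[(H1)] For almost every $y$, the points whose regular forward trajectories approach that of $y$ exponentially, after a time shift, form an immersed $C^1$ manifold $\cW^s(y)$ of dimension $D$ in the energy surface. It is the union of the preimages of the local stable manifolds along the trajectory, saturated by the flow. Its tangent Jacobi fields are bounded for $t\ge0$. Time reversal gives $\cW^u(y)$.
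\item[(H2)] If $F$ is an invariant function, then $F(y)=F(z)$ for almost every pair $(y,z)$ on an energy surface such that $\cW^s(y)$ and $\cW^u(z)$ have a transversal intersection in that surface.
\item[(H3)] If the flow is ergodic on an energy surface, then it is a K-flow and a Bernoulli flow there. In particular it is weakly mixing.
\end{itemize}
Statement (H1) is the stable manifold theorem, and (H2) is Hopf's argument together with absolute continuity; see \cite{KS86,SC87}. The polynomial bounds near singularities required in \cite{KS86} follow from subanalyticity and the \L ojasiewicz inequality. For (H3) see \cite{SC87,CH96,OW98}. We do not quote any local ergodic theorem.

We finish this section by computing the neutral space of a typical trajectory. The first lemma goes back to \cite{SS00}.

\begin{lemma}\label{lem:group}
Let $L_1,\dots,L_m$ be subspaces of dimension at least two with a single block $E$. The group $G$ generated by the groups $SO(L_j)$ is transitive on the spheres of $E$.
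\end{lemma}

\begin{proof}
An invariant subspace either contains $L_j$ or is orthogonal to it, so $G$ acts irreducibly on $E$. A connected irreducible Lie subgroup of $SO(E)$ is closed \cite[Appendix 5]{KN63}. We use induction on $m$. Order the spaces so that the first $m-1$ have a single block $E'$, and put $L=L_m$.

Maximize the norm of the projection to $E'$ over a nonzero orbit. Let $u+w$, with $u\in E'$ and $w\perp E'$, be a maximizer. Irreducibility gives $u\ne0$. By induction we may replace $u$ by any vector of $E'$ of the same length, so it suffices to show $w=0$. Otherwise $P_Lw\ne0$.

If we can choose $u\perp L$, then $g\in SO(L)$ changes the projection from $u$ to the orthogonal sum $u+P_{E'}(gw-w)$. The vectors $gw-w$ span $L$, which is not orthogonal to $E'$, so some $g$ increases the norm. If we cannot, then $P_L$ is injective on $E'$, and we choose $u$ with $P_Lu$ not parallel to $P_Lw$. The derivative $2\langle Xw,u\rangle$ of the squared norm is then nonzero for some $X\in\so(L)$. Both cases contradict maximality.
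\end{proof}

\begin{lemma}\label{lem:rigid}
Consider a regular segment with collisions of types $i_1,\dots,i_m$, let $I=\{i_1,\dots,i_m\}$, and let $M\subset\Omega$ be a germ of a submanifold at the initial point. Suppose that the velocity after $j$ collisions has constant rank on $M$, the same for $j=0,\dots,m$, and let the germ $Y_j$ be its image. Suppose also that along each trajectory from $M$, for every $j\ge1$, the normal vectors of $Y_{j-1}$ satisfy \eqref{eq:neutral} at the $j$th collision. Then the normal space of $Y_0$ at each $v$ is contained in $\cN_I(v)$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:neutral} says that $J\perp\so(L_i)v$. Hence the linear vector fields in $\so(L_{i_j})$ are tangent to $Y_{j-1}$. Let $R_j$ be the $j$th reflection of the given segment. For a nearby trajectory the reflection is $R_jg$, with $g\in SO(L_{i_j})$ close to the identity. So $Y_j\subset R_jY_{j-1}$, and equality holds because the dimensions agree. It follows that $\so(L_j')$ is tangent to $Y_0$, where $L'_j=R_1\cdots R_{j-1}L_{i_j}$.

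The spaces $L'_1,\dots,L'_j$ have the same blocks as $L_{i_1},\dots,L_{i_j}$. Indeed, suppose this is true for $j-1$. The map $R_1\cdots R_{j-1}$ preserves each of these earlier blocks and fixes the vectors orthogonal to all of them. So $L'_j$ and $L_{i_j}$ fail to be orthogonal to the same earlier blocks, and they coincide modulo the sum of those blocks.

The linear vector fields tangent to $Y_0$ form a Lie algebra. Each $v_a$ with $a\ge1$ is nonzero, since a collision occurs in its block. By Lemma \ref{lem:group}, $T_vY_0$ contains $E_a\cap v_a^\perp$ for every $a\ge1$.
\end{proof}

\begin{lemma}\label{lem:neutral}
Let $x=(q,v)$ have a regular forward trajectory which meets only walls in $I$, each of them infinitely often. Suppose that for every $T$ the dimension of the neutral space of $[0,T]$ is constant near $x$. Then for large $T$ this neutral space is $\cN_I(v)$.
\end{lemma}

\begin{proof}
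The dimension is nonincreasing in $T$, so it is constant for $T\ge T_0$. Choose $T_1$ so that all walls of $I$ are met in $[T_0,T_1]$. Apply Lemma \ref{lem:rigid} to this segment and to $M=\Phi^{T_0}\{(q',v):q'\text{ near }q\}$. The normal spaces of the $Y_j$ are the neutral spaces of segments starting at time $0$. Their dimension does not drop during $[T_0,T_1]$, so the hypotheses hold.
\end{proof}

Call $x\in\Omega$ \emph{typical} if its whole trajectory is regular and the following numbers are constant near $x$, for all rational noncollision times $s<t$ and all sets of walls $I,I'$: the dimension of the neutral space of $[s,t]$, and the rank of $(h_I\circ\Phi^s,h_{I'}\circ\Phi^t)$. The rank of an analytic map is locally constant outside a proper analytic subset. Thus the points that are not typical are covered by countably many analytic hypersurfaces.

For a typical point, let $I^+$ and $I^-$ be the sets of walls met infinitely often in the future and in the past. Fix rational noncollision times $t^-<0<t^+$ beyond which no other walls are met.

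\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Idea of the proof}

We prove Theorem \ref{thm2} by induction on $D$. From now on it is assumed in all smaller dimensions, which is no assumption when $D=2$.

Let $F$ be a bounded invariant function, homogeneous of degree zero in $v$. Let $\Sigma\subset\Omega$ be the set of points that have no neighborhood on which $F$ is almost everywhere constant. This set is closed, and it is invariant along regular segments and under scaling of $v$. We have to show that it is empty.

Local ergodic theorems usually assume that almost every singular trajectory is sufficient. This is the Chernov--Sinai Ansatz. We replace it by a weaker property, that neutral vectors are tangent to the singularities, which is easy to verify by induction. It is enough because of \eqref{eq:energy}: after a long time a stable curve is almost neutral, hence almost parallel to the singularities, hence rarely cut.

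We use the resulting estimate twice. First, Hopf's argument and Baire's theorem show that $\Sigma$ is an analytic hypersurface near a dense set of its points. Near trajectories that avoid some walls, the stable and unstable manifolds are taken from the billiards in which these walls are deleted. Second, a recurrence argument shows that such a hypersurface has a neutral conormal. This confines $\Sigma$ to finitely many hyperplanes in velocity space, and then $F$ depends only on $v$.

\begin{remark}
The scheme of a tail bound followed by an argument with small cubes is due to Sinai and Chernov \cite{SC87}; see also \cite{KSS90,LW95}. The use of tame geometry for the singularities comes from \cite{BCST02}. The growth of conormals was studied in \cite{CS07}, and hypersurfaces separating ergodic components in \cite{S09}. The Ansatz was removed for planar billiards in \cite{CS10}, and neutral translations of singular trajectories are central to \cite{S13}. Different subsystems for the past and the future appear in \cite{S92}, and Lemma \ref{lem:neutral} is close in spirit to \cite{S02}.
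\end{remark}

\subsection{Deleting walls}

Let $I$ be a reducible set of walls. Delete all cylinders of other types and let $\cD_I\supset\cD$ be the resulting component. We call its trajectories \emph{$I$-trajectories}. Lifted to $\R^D$, they are products of a free motion in $E_0$ and of billiard motions in the blocks.

The spaces $E_0$ and $E_0\oplus E_a$ are intersections of some of the $A_i$, so they are spanned by lattice vectors. Hence $\T_0=E_0/(\Gamma\cap E_0)$ is a torus acting on $\cD_I$, the projection $\Gamma_a$ of $\Gamma\cap(E_0\oplus E_a)$ to $E_a$ is a lattice, and $\prod_{a\ge1} E_a/\Gamma_a$ finitely covers $\T^D/\T_0$. Each component of the preimage of $\cD_I/\T_0$ is a product $\prod\cD_a$, and it covers $\cD_I/\T_0$. Every $\cD_a$ is a cylindric billiard of dimension less than $D$ which satisfies (ND) and has an irreducible set of walls. We call these billiards the \emph{factors}. By induction they are weakly mixing.

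Some wall is missing from $I$, and a cylinder of that type meets $\cD_I$. So we can fix $\rho>0$ such that, for every reducible $I$, $\cD_I$ contains points at distance more than $2\rho$ from $\cD$. A point \emph{escapes} if its forward $I$-trajectory is regular in each factor and gets farther than $\rho$ from $\cD$.

Let $B_I^+$ be the closure in $\Omega$ of the set of points whose true forward trajectory is regular and meets only walls in $I$. Define $B_I^-$ in the same way for the past. We will use the following observation:
\begin{equation}\label{eq:escape}
\parbox{0.84\textwidth}{if the forward $I$-trajectory of $x$ is regular in each factor and its position stays within $\rho$ of that of an escaping point, then $x\notin B^+_I$.}
\end{equation}
Indeed, the $I$-trajectories of all points near $x$ leave $\overline\cD$.

\begin{lemma}\label{lem:hole}
There is a finite union $Z\subset\R^D$ of hyperplanes through the origin with the following property. Let $I$ be reducible, and consider a level set of $h_I$ on which $v_1,\dots,v_k\ne0$. If it is not contained in $\{v\in Z\}$, then almost every one of its points escapes. In particular $B_I^+$ then has measure zero in the level set.
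\end{lemma}

\begin{proof}
There is a finite set of nontrivial characters $\chi\in E_0$ of $\T_0$ such that every closed subgroup annihilated by none of them is $\rho$-dense. To see this, take a trigonometric polynomial with positive mean that is negative outside the $\rho$-ball, and average it over a coset. Let $Z$ be the union of the hyperplanes $\chi^\perp$ for these characters and all reducible $I$. On a level set as in the statement, the closure $\T'\subset\T_0$ of $\R v_0$ is $\rho$-dense.

On this level set the $I$-flow is the translation by $tv_0$ composed with the flow $\Psi^t$ that has $v_0=0$. Its quotient by $\T_0$ is a factor of a product of weakly mixing flows, so it is weakly mixing. Let $f$ be a bounded invariant function, and let $f_\chi\ne0$ be one of its Fourier components for the action of $\T_0$. Then $|f_\chi|$ is constant and $f_\chi$ is an eigenfunction of $\Psi^t$ with frequency $\lambda=-2\pi\langle\chi,v_0\rangle$. Dividing $f_\chi$ by its composition with the reversal of $v_1,\dots,v_k$ gives an eigenfunction of the quotient with frequency $2\lambda$. Hence $\lambda=0$, and so $f$ is $\T'$-invariant.

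Take for $f$ the indicator of the set of points that do not escape, which is invariant modulo a null set. It vanishes almost everywhere on $\{\dist(q,\cD)>\rho\}$, and therefore on the $\T_0$-saturation of $\{\dist(q,\cD)>2\rho\}$. Almost every trajectory visits the latter set, because the quotient is ergodic. Thus $f=0$.
\end{proof}

By Lemma \ref{lem:hole}, almost every point is typical with $I^+$ irreducible. By Lemma \ref{lem:neutral} it has a sufficient segment, so (H1)--(H3) apply. The next lemma is our substitute for the Ansatz.

\begin{lemma}\label{lem:tangent}
Let $H=\{g=0\}$ be an analytic hypersurface tangent to the flow. For area-almost every $z\in H$ with a regular backward trajectory, the following holds.
\begin{itemize}
\item[(a)] Every Jacobi field that is neutral on $(-\infty,0]$ is tangent to $H$ at $z$.
\item[(b)] For every $\eps>0$ there are a neighborhood $V$ of $z$ and a number $n$ such that $|dg(\xi(s))|\le\eps$ whenever $\xi$ is a Jacobi field along a regular segment $[0,s]$ ending in $V$, with $s\ge n$, $|J(0)|\le1$ and $Q(s)\le0$.
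\end{itemize}
\end{lemma}

\begin{proof}
For (a), reverse time and consider forward trajectories. Split $H$ into countably many pieces and move them by the flow. We may then restrict attention to the points $z\in H$ that meet only the walls of a fixed set $I$, each infinitely often.

Suppose first that, for some $T$, the dimension of the neutral space of $[0,T]$ is not constant near $z$. Then $z$ lies in the proper analytic set $X$ where this dimension is not minimal. Near almost every point of $H\cap X$, the sets $H$ and $X$ coincide. Neutral translations of $z$ stay in $X$, so they are tangent to $H$.

For the remaining points, the neutral space of $[0,\infty)$ is $\cN_I(v)$ by Lemma \ref{lem:neutral}. If $I$ is irreducible, this is the flow direction. If $I$ is reducible, suppose that $\cN_I(v)$ is not tangent to $H$ on a set of such points of positive area. Their small translates along $\cN_I(v)$ fill a set of positive measure $\mu$. The $I$-trajectory of a translate is obtained from a trajectory in $\overline\cD$ by a small translation in $E_0$ and small time shifts in the factors. So it does not escape, contrary to Lemma \ref{lem:hole}.

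For (b), choose $T$ such that $[-T,0]$ and $(-\infty,0]$ have the same neutral space at $z$. The increment $Q(s)-Q(s-T)$ is a nonnegative quadratic form in $\xi(s)$. It depends continuously on the endpoint near $z$, and it dominates a multiple of $|\dot J(s)|^2$. At $z$ its kernel lies in $\ker dg$, by (a). By \eqref{eq:energy} its value is at most $1/(2(n-T))$, while $|J(s)|\le1$. The claim follows by compactness.
\end{proof}

\subsection{The size of stable manifolds}

A \emph{stable path} from $y$ of size $\delta$ and horizon $T\le\infty$ is a $C^1$ curve $x_\sigma$, $0\le\sigma<\sigma_*\le\delta$, with $x_0=y$, such that the trajectories of $x_\sigma$ are regular up to time $T$, and the fields $\partial_\sigma x_\sigma$ satisfy $|J_\sigma(0)|\le1$ and $Q\le0$ up to time $T$. At time $s\le T$ the positions of these trajectories differ by at most
\[
\ell(s)=\int|J_\sigma(s)|\,d\sigma\le\delta,
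\]
and $\ell$ is nonincreasing. The path is \emph{cut at time} $t\le T$ if $x_\sigma$ converges, as $\sigma\to\sigma_*$, to a point $x_*$ whose first singular time is $t$.

\begin{lemma}\label{lem:tail}
There are $c,C>0$ with the following property. For every $\eps>0$ there is $n$, and for all small $\delta$ there is a set $G_\delta$ with $\mu(G_\delta)\le\eps\delta$, such that if a stable path from $y$ of size $\delta$ is cut at a time $t\ge n$, then
\[
\Phi^sy\in G_\delta\cap N_{C\ell(t-1)}(\cS_1)
\]
for all $s$ in a subinterval of $(t-1,t)$ of length $c$.
\end{lemma}

\begin{proof}
The trajectories of $y$ and $x_*$ have boundedly many collisions in $(t-1,t)$. So both are in free flight on some subinterval of length $c$. There their positions differ by at most $\ell(t-1)$, hence their velocities differ by at most $2\ell(t-1)/c$. Since $\Phi^sx_*\in\cS_1$, this gives $\Phi^sy\in N_{C\ell(t-1)}(\cS_1)$.

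Lemma \ref{lem:tangent}(b) applies at almost every point of $\cS_1$, with $g$ the signed distance to $\cS_1$. Choose finitely many of its neighborhoods $V_j$, compactly contained in $\Omega$, and open sets $V_j'\Subset V_j$, such that the compact set $X=\cS_1\setminus\bigcup V_j'$ has area at most $\eps$. Let $n-1$ exceed the corresponding times.

If $\Phi^sx_*\in X$, then $\Phi^sy\in N_{C\delta}(X)$. If $\Phi^sx_*\in V'_j$ and $\delta$ is small, then all trajectories of the path are in free flight for a fixed time before $s$. So they are close in velocity as well as in position, and $\Phi^sx_\sigma\in V_j$ for all $\sigma$. Integrating $|dg|\le\eps$ along the path gives $|g(\Phi^sy)|\le\eps\delta$. We can therefore take
\[
G_\delta=N_{2\eps\delta}(\cS_1)\cup N_{C\delta}(X).
\]
By \eqref{eq:mink} its measure is at most $C'\eps\delta$ for small $\delta$, with $C'$ independent of $\eps$.
\end{proof}

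\begin{lemma}\label{lem:leaves}
Let $\bar x$ have a regular forward trajectory and lie on a sufficient regular segment. The space $T^+$ of Jacobi fields at $\bar x$ that are bounded for $t\ge0$ is Lagrangian. For every $\theta>0$ there is a neighborhood $U$ of $\bar x$ with the following properties.
\begin{itemize}
\item[(a)] For almost every $y=(q,v)\in U$, $\cW^s(y)$ contains a graph through $y$ over a ball with center $q$ and radius $r(y)>0$. Its tangent spaces are $\theta$-close to $T^+$. We call it the leaf of $y$.
\item[(b)] For every $\eps>0$ there is a compact subset $S$ of an embedded analytic hypersurface, whose unit conormals are $\theta$-close to $T^+$ and satisfy $J\perp v$, such that for small $\delta$
\[
\mu\{y\in U:\ r(y)<\delta,\ \dist(y,S)>\theta\delta\}\le\eps\delta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
A field is in $T^+$ if and only if $Q\le0$ at all times. Such a field has $\int_0^\infty|\dot J|^2dt<\infty$. For two such fields, $\omega$ tends to zero along a sequence of times, so $T^+$ is isotropic.

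As a neighborhood $U^*$ shrinks to $\bar x$, the time $n_0$ up to which all its trajectories are regular tends to infinity. By compactness, unit vectors over $U^*$ with $Q\le0$ on $[0,n_0]$ are then as close to $T^+$ as we wish. This applies to the tangent vectors of stable manifolds, so $\dim T^+=D$. By Lemma \ref{lem:sing} it also applies to the conormals of the smooth part of every $\cS_n\cap U^*$. Fix a small $U^*$, a neighborhood $U\Subset U^*$ of $\bar x$, and a much smaller number $r_0$.

On a sufficient segment, the increment of $Q$ is positive definite on the fields with $J,\dot J\perp v$. Take such a field with $Q\le0$ at all times. If it follows a segment close to the given one starting at a time $s'\ge1$, then $Q(s')\le-c|J(s')|^2$, and so $|J(s'-1)|^2\ge(1+2c)|J(s')|^2$. Hence $|J|$ decays exponentially in the time spent in $U^*$. Let $\tau(y,s)$ be the time spent in $U$ by the trajectory of $y$ during $[0,s]$. For a stable path from $y$ of size $\delta\le r_0$, with infinite horizon and $J_\sigma,\dot J_\sigma\perp v$, we obtain
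\begin{equation}\label{eq:contract}
\ell(s)\le Ce^{-c\tau(y,s)}\delta .
\end{equation}
Any path in $\cW^s(y)$ can be made to satisfy the orthogonality conditions, by moving its points along the flow by times $O(\delta)$.

Let $r(y)\le r_0$ be the largest radius over which $\cW^s(y)$ contains a graph through $y$. This graph is Lipschitz and satisfies (a). For almost every $y\in U$, $\tau(y,s)$ grows linearly. By \eqref{eq:contract} and (H1), the graph continues past each of its boundary points that has a regular forward trajectory. Consequently, if $r(y)<\delta<r_0$, some radius of the graph gives a stable path of size $\delta$ which satisfies \eqref{eq:contract} and is cut.

Take $n$ and $G_\delta$ from Lemma \ref{lem:tail}, and let $Y$ be the set of $y\in U$ whose path is cut at a time $t\ge n$. Put $G_{\delta,m}=G_\delta\cap N_{Ce^{-cm}\delta}(\cS_1)$. Then
\begin{align*}
c\,\mu(Y)&\le\sum_{m\ge0}\int_U\int_0^\infty 1_{\{m\le\tau(y,s)<m+1\}}\,1_{G_{\delta,m}}(\Phi^sy)\,ds\,d\mu(y)\\
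&\le\sum_{m\ge0}\mu(G_{\delta,m})\le\delta\sum_{m\ge0}\min(\eps,Ce^{-cm}).
\end{align*}
For the second inequality, substitute $z=\Phi^sy$. For fixed $z$, the times $s$ with $\Phi^{-s}z\in U$ and $m\le\tau(\Phi^{-s}z,s)<m+1$ have total length at most one. The last sum tends to zero with $\eps$.

If the path is cut before time $n$, its endpoint $x_*$ lies in $\cS_n$. Choose a compact subset $S$ of the smooth part of $\cS_n\cap U^*$, and a relatively open $S'$ whose closure lies in the relative interior of $S$. We can arrange that the part of $\cS_n\setminus S'$ in a compact neighborhood of $\overline U$ has area at most $\eps$. By \eqref{eq:mink}, the points $y$ with $x_*\notin S'$ have measure $O(\eps\delta)$. If $x_*\in S'$, then the conormal of $S$ and the tangent vectors of the path are close to the same Lagrangian space. So the path is almost parallel to $S$, and $\dist(y,S)\le\theta\delta$ if $U^*$ was small enough. This proves (b).
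\end{proof}

Lemmas \ref{lem:hole}--\ref{lem:leaves} use Theorem \ref{thm2} only in smaller dimensions. They therefore hold for all the factors too, and in both directions of time.

\subsection{Hopf's argument}

\begin{proposition}\label{prop:local}
Let $\bar x$ be typical, with associated $I^\pm$ and $t^\pm$.
\begin{itemize}
\item[(a)] If $I^+$ or $I^-$ is irreducible, then $\bar x\notin\Sigma$.
\item[(b)] Otherwise $\bar x$ has a neighborhood $U$ with the following property. Put
\[
B=\{x\in U:\ \Phi^{t^+}x\in B^+_{I^+},\ \Phi^{t^-}x\in B^-_{I^-}\}.
\]
If $U'\subset U$ is open and $\Sigma\cap U'\subset B$, then the velocity of $\Phi^{t^+}x$ lies in $Z$ for every $x\in\Sigma\cap U'$.
\end{itemize}
\end{proposition}

\begin{proof}
In case (a), $\bar x$ lies on a sufficient segment by Lemma \ref{lem:neutral}. In this case we replace both $I^\pm$ by the set of all walls, and we take $t^\pm=0$ and $U'=U$. In both cases put $h^\pm=h_{I^\pm}\circ\Phi^{t^\pm}$. These maps are submersions near $\bar x$. We will show that $F$ is locally a function of $h^+$ in $U'$.

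\medskip\noindent{\bf Step 1: The leaves.}
Let $T^+$ and $T^-$ be the spaces of Jacobi fields at $\bar x$ bounded in the future and in the past. Let $\cN^\pm\subset T^\pm$ be spanned by the Hamiltonian vectors of the components of $h^\pm$. Thus $\ker dh^\pm=(\cN^\pm)^\omega$, the $\omega$-orthogonal complement. A field bounded in both directions has constant $|J|$, by convexity, so it is neutral. By Lemma \ref{lem:neutral},
\begin{equation}\label{eq:cap}
T^+\cap T^-=\cN^+\cap\cN^- .
\end{equation}

In case (a), let $\cW^\pm(y)$ be the stable and unstable leaves of Lemma \ref{lem:leaves}. In case (b), Lemma \ref{lem:neutral} shows that $\Phi^{t^+}\bar x$ has a sufficient forward segment in each factor of $I^+$. So Lemma \ref{lem:leaves} applies to each factor. At $\Phi^{t^+}y$, take the product of the stable leaves of the factors and of a small ball of positions in $E_0$. Let $\cW^+(y)$ be its preimage under $\Phi^{t^+}$. Define $\cW^-(y)$ in the same way from $I^-$ and $t^-$.

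In both cases $T^\pm$ is Lagrangian, $h^\pm$ is constant on $\cW^\pm(y)$, and the tangent spaces of $\cW^\pm(y)$ are $O(\theta)$-close to $T^\pm$. In case (b), Lemma \ref{lem:hole} and \eqref{eq:escape} show that for almost every $y$, both leaves miss $B$.

\medskip\noindent{\bf Step 2: Long leaves intersect.}
The map $(h^+,h^-)$ has constant rank. So there is a set $\tilde h$ of components of $h^+$ such that $(\tilde h,h^-)$ is a submersion and $h^+$ is a function of it. The restriction of $d\tilde h$ to $T^-$ is onto. Indeed, a combination of its components that vanishes on $T^-$ has its Hamiltonian vector in $T^-\cap\cN^+\subset\cN^-$. It is then a combination of the components of $dh^-$, hence trivial.

It follows that $\cW^-(z)\cap\{\tilde h=\tilde h(z)\}$ is a manifold contained in the level set of $h^+$ through $z$. Its tangent spaces are close to $V=T^-\cap\ker dh^+$. By \eqref{eq:cap},
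\[
T^+\subset\ker dh^+\subset(T^+\cap T^-)^\omega=T^++T^- ,
\]
so $T^++V=\ker dh^+$. The implicit function theorem now gives a number $K$, depending only on $\bar x$, with the following property when $\theta$, $U$ and $\delta$ are small. If $y,z$ lie on one level set of $h^+$ at distance at most $\delta$, and $\cW^+(y)$, $\cW^-(z)$ have radii at least $K\delta$, then these leaves meet within distance $O(K\delta)$ of $y$ and $z$. In case (a) they meet transversally in the energy surface.

Call a point \emph{long} if both of its leaves have radius at least $K\delta$. On almost every level set,
\begin{equation}\label{eq:hopf}
F(y)=F(z)\quad\text{for almost all pairs of long points with }|y-z|\le\delta ,
\end{equation}
provided $y,z$ lie in a fixed compact subset of $U'$ and $\delta$ is small. In case (a) this is (H2). In case (b), $y$ and $z$ are joined by a curve in $U'\setminus B$. The curve misses $\Sigma$, and $F$ has a locally constant version outside $\Sigma$.

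\medskip\noindent{\bf Step 3: Few cells have no long points.}
Take coordinates $(u,h^+)$ in $U$ and a coordinate box compactly contained in $U'$. Divide the range of $u$ into equal cubes of size comparable to $\delta$, so small that any two points of adjacent cubes on one level set are within distance $\delta$. A \emph{cell} is such a cube in one level set. A cell is \emph{bad} if its long points have measure zero in it.

Apply Lemma \ref{lem:leaves}(b) to all the leaves used in Step 1. Apart from a set of measure $O(\eps\delta)$, the points that are not long lie within $O(\theta K\delta)$ of one of at most $2D$ compact pieces of embedded hypersurfaces.

These hypersurfaces are uniformly transversal to the level sets of $h^+$. Indeed, their unit conormals are close to the spaces
\[
T_0^\pm=\{\xi\in T^\pm:\ J(t^\pm)\perp\cN_{I^\pm}(v(t^\pm))\}.
\]
We have $T_0^+\cap\cN^+=0$, and \eqref{eq:cap} gives $T_0^-\cap\cN^+\subset T_0^-\cap\cN^-=0$. So the conormals stay at a distance from $\cN^+$ that depends only on $\bar x$.

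For small $\delta$, the neighborhoods of these hypersurfaces therefore cover a fraction $O(\theta K)$ of any cell, with a constant independent of $\eps$. We fix $\theta$, and with it $U$, so that this fraction is less than $1/2$. At least half of each bad cell then lies in the exceptional set. Hence the union of the bad cells has measure $O(\eps\delta)$.

\medskip\noindent{\bf Step 4: Conclusion.}
Fix a coordinate $u_j$. The columns of cells in the direction $u_j$ that contain a bad cell have total measure $O(\eps)$. In almost every other column, $F$ is constant on almost all long points, by \eqref{eq:hopf}. The measure of the points that are not long tends to zero with $\delta$. Letting $\delta\to0$ and then $\eps\to0$, we see that $F$ is an $L^1$ limit of functions independent of $u_j$. So $F$ is a function of $h^+$ in the box.

In case (a), $h^+=|v|^2$, and $F$ is locally constant by homogeneity. In case (b), the part of $\Sigma$ in the box is a union of level sets of $h^+$. The image of each under $\Phi^{t^+}$ is an open piece of a level set of $h_{I^+}$, and it is contained in $B^+_{I^+}$. By Lemma \ref{lem:hole} it lies in $\{v\in Z\}$.
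\end{proof}

\subsection{Jumps across hypersurfaces}

\begin{proposition}\label{prop:jump}
Suppose that $U$ is open and $H=\Sigma\cap U$ is an analytic hypersurface. Then its conormal $\xi$ satisfies $Q(\xi)=0$.
\end{proposition}

\begin{proof}
Suppose not. Shrinking $U$ and reversing time if necessary, we may assume $H=\{g=0\}$ and $Q(\xi)>0$. Since $\Sigma$ is invariant, $H$ is tangent to the flow. By Lemma \ref{lem:sing}, $H\cap\cS_n$ has area zero for every $n$. We can choose $\bar x\in H$ such that one of the following holds:
\begin{itemize}
\item[(i)] all points of $H$ near $\bar x$ have a singular collision within a bounded backward time;
\item[(ii)] Lemma \ref{lem:tangent}(b) applies at $\bar x$.
\end{itemize}
Indeed, if the points with a past singularity have positive area in $H$, then by subanalyticity we obtain (i). Otherwise Lemma \ref{lem:tangent} gives (ii).

Let $\Pi\Subset U$ be a small ball in a cross-section to the flow through $\bar x$, with its flux measure $\nu$. Put $\Pi_\delta=\Pi\cap\{|g|\le\delta\}$, so that $\nu(\Pi_\delta)\sim c_\Pi\delta$ as $\delta\to0$, with $c_\Pi>0$. For almost every $y\in\Pi_\delta$, let $T(y)$ be the time of its $k$th return to $\Pi_\delta$. Then $T(y)\ge ck$, and the map $y\mapsto\Phi^{T(y)}y$ preserves $\nu$.

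Fix $y$ and $T=T(y)$. The nearby points that have the same velocity as $y$ at time $T$ form a graph over the positions. Its tangent fields have $Q\le0$ on $[0,T]$, so its slope is uniformly bounded. Normalize $g$ so that $\xi(\bar x)=(e,e')$ with $|e|=1$. For the tangent vector $\eta=(e,\dot K)$ of the graph,
\[
\omega(\xi(\bar x),\eta)=\langle e',e\rangle-\langle e,\dot K\rangle\ge Q(\xi(\bar x))>0 .
\]
Starting from $y$, move the position in the direction $\pm e$ that decreases $|g|$, keeping the velocity at time $T$ fixed. This gives a stable path of horizon $T$, which can be continued as long as its trajectory is regular on $[0,T]$. Within size $C_1\delta$ the path either reaches $H$ or is cut. The constant $C_1$ does not depend on $k$ or on the small section $\Pi$.

Suppose the path reaches $x\in H$ without being cut. Then $\Phi^Tx\in\Sigma$, and $\Phi^Tx$ is within $C_1\delta$ of $\Phi^Ty\in\Pi$. So $\Phi^Tx\in H$. Now fix $\Pi$ small and $k$ large. In case (i) we have a contradiction, because the segment ending at $\Phi^Tx$ is regular. In case (ii), apply Lemma \ref{lem:tangent}(b) with $\eps=1/(2C_1)$ and integrate along the path. We get $|g(\Phi^Ty)|\le\delta/2$. In either case, the points $y$ whose path is not cut have measure at most
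\begin{equation}\label{eq:half}
\nu(\Pi_{\delta/2})=\big(\tfrac12+o(1)\big)\nu(\Pi_\delta).
\end{equation}

It remains to estimate the points whose path is cut. Given $\eps>0$, take $n$ and $G=G_{C_1\delta}$ from Lemma \ref{lem:tail}. If the cut occurs at a time $t\ge n$, the trajectory of $y$ spends time at least $c$ in $G$ before $T(y)$. The segments up to the first return are disjoint, so
\[
\int_{\Pi_\delta}\int_0^{T(y)}1_G(\Phi^sy)\,ds\,d\nu(y)\le k\mu(G).
\]
These points therefore have measure at most $kC_1\eps\delta/c$.

If the cut occurs before time $n$, then $y$ is within $O(\delta)$ of both $H$ and $\cS_n$. The compact set $H\cap\cS_n\cap\overline\Pi$ is null in $H\cap\overline\Pi$, since short flow lines through it lie in $H\cap\cS_{n+1}$. For small $\delta$, such points $y$ lie in the part of $\Pi_\delta$ over any prescribed neighborhood of this compact set. So their measure is $o(\delta)$.

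As $\eps$ is arbitrary, the points whose path is cut have measure $o(\delta)$. Together with \eqref{eq:half} this contradicts $\nu(\Pi_\delta)\sim c_\Pi\delta$.
\end{proof}

\begin{lemma}\label{lem:res}
A nonempty hypersurface $H$ as in Proposition \ref{prop:jump} contains a point with $v\in Z$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:jump} applies also to the local images of $H$ along regular segments. So the conormal has $Q\equiv0$, and is neutral, along every regular segment starting in $H$. In particular $\dot J=0$. This means that $H$ and its images are locally of the form $\{v\in Y\}$ for hypersurfaces $Y\subset\R^D$. By Lemma \ref{lem:sing}, almost every point of $H$ has a regular forward trajectory.

Among the regular forward segments starting in $H$, choose one that meets the largest number of different walls. Let $x$ be its initial point and $I$ its set of walls. Regular forward trajectories starting in $H$ near $x$ meet only walls in $I$.

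By Lemma \ref{lem:rigid} with $M=H$, the normal of $Y$ lies in $\cN_I(v)$ near $x$. Since $\Sigma$ is invariant under scaling, $v$ is tangent to $Y$, so $I$ is reducible. Thus near $x$ the hypersurface $H$ is a union of open pieces of level sets of $h_I$, on which $v_1,\dots,v_k\neq0$, and it is contained in the closed set $B_I^+$. Lemma \ref{lem:hole} shows that the velocity of $x$ lies in $Z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

The points that are not typical are covered by countably many compact subsets of analytic hypersurfaces. By Proposition \ref{prop:local}(a), every typical point of $\Sigma$ falls under case (b) of that proposition. There are countably many choices of $(I^\pm,t^\pm)$, and for each choice countably many of the neighborhoods $U$ cover the corresponding points. So $\Sigma$ is covered by countably many compact sets, each contained either in an analytic hypersurface or in one of the sets $B$.

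Let $O$ be an open set meeting $\Sigma$. By Baire's theorem there is an open $U'\subset O$ such that $\Sigma\cap U'$ is nonempty and lies in one of these compact sets. If it lies in a set $B$, we may take $U'\subset U$. Proposition \ref{prop:local}(b) then puts $\Sigma\cap U'$ in a finite union of analytic hypersurfaces, and we apply Baire's theorem again.

In either case we find a small ball in $O$, centered at a point of $\Sigma$, in which $\Sigma$ is contained in an analytic hypersurface $H$ that divides the ball into two connected parts. The function $F$ is constant on each part. The two constants differ, because the center belongs to $\Sigma$. So $\Sigma=H$ in the ball, and by Lemma \ref{lem:res}, $O$ contains a point of $\Sigma$ with $v\in Z$. Since $O$ was arbitrary and $Z$ is closed,
\[
\Sigma\subset\cD\times Z .
\]

As $\cD$ is connected, $F$ is almost everywhere constant on the product of $\cD$ with each component of $\R^D\setminus Z$. Thus $F=\varphi(v)$ almost everywhere. Invariance at collisions gives $\varphi\circ R_n=\varphi$ almost everywhere, for all $n$ in an open subset of the unit sphere of $L_i$ and for each wall $i$. The products of pairs of such reflections generate $SO(L_i)$. By Lemma \ref{lem:group}, $\varphi$ is constant. This proves ergodicity. The Bernoulli property follows from (H3), and the induction is complete. \qed

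\subsection{Proof of Theorem \ref{thm1}}

Give $\R^{dN}$ the metric $\sum m_i|q_i|^2$, so that elastic collisions are specular reflections.

In a Sinai table, the system is a cylindric billiard with the cylinders
\[
\{|q_i-q_j|<2r\}\quad\text{and}\quad\{\dist(q_i,O)<r\},\quad O\text{ a scatterer}.
\]
Here $\cD$ is the whole configuration space, so it is invariant under permutations of the balls. Note that if a set $I$ of types contains all the walls, then $\cD$ is dense in $\cD_I$, because $\partial\cD\cap\cD_I$ has codimension at least two.

If no pair of balls gave a wall, $\cD$ would be dense in a product of components of the one-ball table. By symmetry these components would coincide, which is impossible since the product would contain overlapping balls. So one pair, and by symmetry every pair, gives a wall. If no scatterer gave a wall, $\overline\cD$ would be invariant under simultaneous translations of the balls, which is also impossible. The spaces $L$ of the pairs have a single block $\{\sum m_iv_i=0\}$. The space $L$ of a scatterer wall consists of all velocities of one ball. It is not orthogonal to this block, and together they span $\R^{dN}$. So the set of walls is irreducible.

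In a box with sides $l_1,\dots,l_d$, the centers move in a box with sides $l_a-2r$. Unfold it by reflections to the torus with sides $2(l_a-2r)$. The original flow is a factor of the cylindric billiard with the cylinders
\[
\{|q_i-\sigma q_j|<2r\},\qquad i<j,\quad \sigma=\mathrm{diag}(\pm1,\dots,\pm1).
\]
The unfolded configuration space consists of $2^{dN}$ copies of the original one. Adjacent copies meet, since by translating and relabeling a configuration we can bring any ball to any face of the box. So the unfolded space is connected. It has some wall, and by symmetry every triple $(i,j,\sigma)$ is a wall.

The spaces $L_{ij\sigma}$ and $L_{ij\sigma'}$ intersect nontrivially when $\sigma,\sigma'$ differ in one sign, because $d\ge2$. The spaces of two pairs with one ball in common are not orthogonal. A vector orthogonal to all the spaces satisfies $v_i=\sigma v_j$ for all $\sigma$, so it is zero. Again the set of walls is irreducible.

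It remains to check (ND). In a box, use coordinates scaled by the lengths $l_a-2r$, so that the lattice does not depend on $r$. In both containers the cylinders have the form $\{f_\alpha(q,r)<0\}$, where $f_\alpha$ is analytic near its zero set and $\partial_rf_\alpha<0$ there. Condition (ND) fails at $(q,r)$ exactly when there is a probability vector $\lambda$ with
\[
\lambda_\alpha f_\alpha(q,r)=0\ \text{ for all }\alpha,\qquad
\sum_\alpha\lambda_\alpha\,d_qf_\alpha(q,r)=0 .
\]
Restrict $q$ to a fundamental domain and $r$ to a bounded interval $(0,r_1]$, with $2r_1<\min l_a$ in the case of a box. Then only finitely many $\alpha$ are involved, and the solutions $(q,r,\lambda)$ form a bounded subanalytic set. It splits into finitely many connected smooth strata, on each of which the support of $\lambda$ is constant. Along a stratum,
\[
0=\sum_\alpha\lambda_\alpha\,df_\alpha=\Big(\sum_\alpha\lambda_\alpha\,\partial_rf_\alpha\Big)dr ,
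\]
so $r$ is constant. Hence the set $\mathcal R$ of radii for which (ND) fails is finite in each such interval. It is therefore countable and bounded away from zero. For $r\notin\mathcal R$, Theorem \ref{thm2} applies, and ergodicity and the Bernoulli property pass to factors. \qed

\end{document}
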